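\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1:}}
\newcommand{\pfclaim}[1]{\smallskip\noindent{\em Proof of Claim #1:}}

\title{On incomplete sums of three large sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that three subsets of the circle have measures $\mu_1\le\mu_2\le\mu_3$ adding up to $1-\delta$, and that their sum is not the whole circle. The $3k-4$ conjecture for distinct summands predicts that, when $\delta<\mu_1$, a common dilation takes the sets into arcs of lengths $\mu_i+\delta$. We prove this for $\delta<\frac{\sqrt3}{2}\mu_1$. We reach the sharp threshold $\delta<\mu_1$ when $\mu_2>\frac32\delta$, and also when the two smallest sets are negatives of each other. The same results hold asymptotically in groups of large prime order.
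\end{abstract}

\maketitle

2020 AMS MSC: Primary: 11P70; Secondary: 11B13, 11B30.

Key words: Sumset, nonbasis, circle group, Freiman's $3k-4$ theorem.

\section{Introduction}

Let $G$ be either the group $\Z_p$ of prime order $p$ or the circle $\T=\mathbb R/\Z$ with its Haar measure $\mu$. A {\em trio} in $G$ is a triple $(A,B,C)$ of nonempty subsets with $0\notin A+B+C$; the term is from \cite{BDM}. Every pair with $A+B\ne G$ yields a trio, in which $C$ is the complement of $-(A+B)$. Up to translation, the trios $(A,A,A)$ are the nonbases of order three. The {\em deficit} of a trio is
$$r=p+1-|A|-|B|-|C| \quad\mbox{in } \Z_p,\qquad \delta=1-\mu(A)-\mu(B)-\mu(C)\quad\mbox{in }\T.$$
It is nonnegative by the theorems of Cauchy--Davenport and Raikov.

Bajnok and Pach \cite{BP} found the sumset sizes of the largest nonbases of orders two and three in all finite abelian groups. Behind their question lies a broader one: How far below the maximum does the structure of the extremal examples persist? Call a trio in $\Z_p$ {\em linear} if its sets lie in arithmetic progressions that have a common difference and at most $|A|+r$, $|B|+r$, $|C|+r$ terms. Call a trio in $\T$ {\em linear} if, for some positive integer $N$, the map $x\mapsto Nx$ takes its sets into closed arcs of lengths $\mu(A)+\delta$, $\mu(B)+\delta$, $\mu(C)+\delta$. The $3k-4$ conjecture for distinct summands says that a trio is linear as soon as each of its sets has at least $r+3$ elements, or measure greater than $\delta$; see \cite{Bi,HSZ}, \cite[Chapter 19]{Gb}, and \cite{CR}.

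Our main result covers most of the conjectured range on the circle.

\begin{theorem}\label{circle}
Let $(A,B,C)$ be a trio of compact subsets of $\T$ whose measures, in increasing order, are $\mu_1\le\mu_2\le\mu_3$. Suppose that $\delta<\mu_1$. Then the trio is linear in each of the following cases:
\begin{enumerate}
\item $\delta<\frac{\sqrt3}{2}\mu_1$;
\item $\delta<\frac23\mu_2$;
\item $B=-A$ and $\mu(A)=\mu_1$.
\end{enumerate}
\end{theorem}

It has the following counterpart modulo a prime.

\begin{theorem}\label{prime}
Let $\varepsilon>0$, and let $p$ be a sufficiently large prime in terms of $\varepsilon$. Let $(A,B,C)$ be a trio in $\Z_p$ whose sizes, in increasing order, are $n_1\le n_2\le n_3$. Suppose that $r\le n_1-3$ and $r\le(1-\varepsilon)n_1$. Then the trio is linear in each of the following cases:
\begin{enumerate}
\item $r\le(\frac{\sqrt3}{2}-\varepsilon)n_1$;
\item $r\le(\frac23-\varepsilon)n_2$;
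\item $B=-A$ and $|A|=n_1$.
\end{enumerate}
\end{theorem}

For instance, (1) applies when $|A|\ge|B|$, $|A+B|\le|A|+1.86|B|-4$, and $A+B$ misses at least $1.16r+3$ elements. By (3), a set with $|A|\le p/4$ and $|A-A|\le(3-\varepsilon)|A|-4$ lies in a progression of $|A-A|-|A|+1$ terms.

For comparison, Grynkiewicz proved the conjecture when $r/p$ is below an extremely small constant \cite[Theorem 21.8]{Gb}, and Candela and de Roton \cite{CR} carried this over to the circle. More recently, Grynkiewicz \cite{Gh} reached, up to additive constants, the range $|A+B|\le|A|+1.0527|B|$ with $|C|\ge9r$. For difference sets, Lev and Shkredov \cite{LSh} treated $|A-A|<2.6|A|-3$ with $|A|<0.0045p$. For $A=B$, see also \cite{LSe}.

The bound $\delta<\mu_1$ cannot be relaxed in (2) or (3): take $A=[0,\ell]\cup[10\ell,11\ell]$ with $\ell$ small, and $B=[0,\ell]$ or $B=-A$. We do not settle the whole conjecture. On the circle we leave open the general case in which $\frac{\sqrt3}{2}\mu_1\le\delta<\mu_1$ and $\delta\ge\frac23\mu_2$. Modulo $p$ we also lose an $\varepsilon$ and need $p$ to be very large.

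Our method replaces the group algebra, in which $y^p=1$, by the field in which $y^p=1+zy$. A trio of sets becomes a trio of subspaces, and the full symmetric group now acts. Linear analogues of addition theorems go back to Hou, Leung, and Xiang \cite{HLX}; the closest to ours are \cite{CZ,MZ}. The use of a large Galois group is borrowed from the uniform position principle of Castelnuovo theory \cite{Ha}, and our growth estimates adapt Petridis's proof \cite{Pe} of Pl\"unnecke's inequality.

Section 2 collects the tools and Section 3 treats subspaces. Theorems \ref{circle} and \ref{prime} are proved in Sections 4 and 5.

\section{Preliminaries}

We rely on four known results.

\begin{theorem}[The $3k-4$ Theorem; \cite{BG,LS}, see {\cite[Theorem 1.1]{Gh}}]\label{Z}
Let $X,Y\subset\Z$ be finite, with $|X+Y|\le|X|+|Y|+r-1$ and $|X|,|Y|\ge r+3$. Let $d$ be the greatest common divisor of $(X-X)\cup(Y-Y)$. Then $X$ and $Y$ lie in progressions of difference $d$ with at most $|X|+r$ and $|Y|+r$ terms, and $X+Y$ contains such a progression with $|X|+|Y|-1$ terms.
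\end{theorem}

\begin{theorem}[Raikov, Kneser; \cite{Kn}]\label{Kn}
Let $A,B\subset\T$ be nonempty open sets with $\mu(A+B)<1$. Then $\mu(A+B)\ge\mu(A)+\mu(B)$. If equality holds, then some map $x\mapsto Nx$ with $N\ge1$ takes $A$ and $B$ into closed arcs of lengths $\mu(A)$ and $\mu(B)$.
\end{theorem}

\begin{theorem}[Grynkiewicz; {\cite[Theorem 21.8]{Gb}}, see {\cite[Theorem 2.1]{CR}}]\label{small}
There is a constant $c_0>0$ such that every trio in $\Z_p$ with $r\le c_0p-2$ and all sizes at least $r+3$ is linear.
\end{theorem}

\begin{theorem}[Green; \cite{Gr}]\label{removal}
If $A,B,C\subset\Z_p$ and the equation $a+b+c=x$ has $o(p^2)$ solutions in $A\times B\times C$, then all of them can be destroyed by removing $o(p)$ elements from each set.
\end{theorem}

We also need a linear relative of Ruzsa's version \cite{Ru} of Pl\"unnecke's inequality for different summands. A star denotes a dual space or a transpose.

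\begin{lemma}\label{sing}
Let $Z$ and $H$ be vector spaces with $\dim H<\dim Z<\infty$. Let $\phi_i:Z\to H$ and $\psi_i:Z\to H^*$ be finitely many linear maps with $\psi_j^*\phi_i=\phi_i^*\psi_j$ for all $i,j$. Then $\sum_i\psi_i^*\phi_i:Z\to Z^*$ is singular.
\end{lemma}

\begin{proof}
Write $\Phi K=\sum_i\phi_iK$, $\Psi K=\sum_j\psi_jK$, and $\Psi^*X=\sum_j\psi_j^*X$. Build a chain $0=K_0\subsetneq K_1\subsetneq\cdots$ ending at $Z$ by choosing each $K_l$ to minimize
$$\lambda_l=\dim(\Psi K_l/\Psi K_{l-1})/z_l,\qquad z_l=\dim(K_l/K_{l-1}).$$
Then $\lambda_1\le\lambda_2\le\cdots$, and $\dim(\Psi K_l/\Psi Y)\le\lambda_l\dim(K_l/Y)$ whenever $K_{l-1}\subseteq Y\subseteq K_l$.

For $X\supseteq\Phi K_{l-1}$, put $X'=X+\phi_iK_l$ and $Y=\{k\in K_l:\phi_ik\in X\}$. We have $\Psi^*X'=\Psi^*X+\phi_i^*\Psi K_l$ and $\phi_i^*\Psi Y\subseteq\Psi^*X$, so
$$\dim(\Psi^*X'/\Psi^*X)\le\lambda_l\dim(K_l/Y)=\lambda_l\dim(X'/X).$$
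With $f_l=\dim(\Phi K_l/\Phi K_{l-1})$, iteration gives $\dim\Psi^*\Phi K_j\le\sum_{l\le j}\lambda_lf_l$.

If $\sum_i\psi_i^*\phi_i$ were invertible, the left side would be at least $\dim K_j$. All partial sums of $\sum_l(\lambda_lf_l-z_l)$ would then be nonnegative, and in particular $\lambda_1>0$. Partial summation against the nonincreasing weights $1/\lambda_l$, followed by the Cauchy--Schwarz inequality, would give
$$\dim H\ge\sum_lf_l\ge\sum_l\frac{z_l}{\lambda_l}\ge\frac{(\dim Z)^2}{\sum_l\lambda_lz_l}\ge\frac{(\dim Z)^2}{\dim H},$$
a contradiction.
\end{proof}

\section{Trios of subspaces}

Let $\Gamma$ be a set of size $n$, and let $\Sym(\Gamma)$ act faithfully by automorphisms on an infinite field $E$. It then acts on the algebra $E^\Gamma$ by $(\pi f)(\pi P)=\pi(f(P))$. For subspaces $X$ and $Y$, we write $XY$ for the span of the products, and $X(-\Delta)$ for the elements of $X$ that vanish on $\Delta\subseteq\Gamma$. We put $\Sigma f=\sum_{P\in\Gamma}f(P)$, and $X^\perp$ refers to the form $\Sigma(ff')$.

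We use three facts freely. By Galois descent, a subspace that is stable under a subgroup has a basis of vectors fixed by that subgroup. The common zeros of such a subspace form a union of orbits. Finally, if $X$ is stable under $\Sym(\Delta)$, then
\begin{equation}\label{mds}
\dim X|_{\Delta'}=\min\{|\Delta'|,\dim X|_\Delta\}\qquad\mbox{for all }\Delta'\subseteq\Delta,
\end{equation}
because this holds for some $\Delta'$ of each size.

Throughout this section, $U,V,W$ are $\Sym(\Gamma)$-stable subspaces of dimensions $a,b,c$, with $\Sigma(UVW)=0$ and $a+b+c\le n$. We fix a set $D\subset\Gamma$ of size $m$, put $D'=\Gamma\setminus D$ and $U_0=U(-D)$, and assume that
$$b,c\le m\le a-2,\qquad g:=n-m-b-c<\min\{b,c\}.$$
A {\em tangent} for a subspace $X$ at a point $P\in D$ is a nonzero linear functional $\tau$ on $U_0$ such that
$$\sum_ix_if_i=0\quad(x_i\in U_0,\ f_i\in X)\qquad\Longrightarrow\qquad\sum_i\tau(x_i)f_i(P)=0.$$
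One may think of $\tau$ as differentiation at $P$.

\begin{proposition}\label{tangent}
Under these assumptions we have the following.
\begin{enumerate}
\item If $b=c=m$, then $U$ has a tangent at every point of $D$.
\item Suppose that $y\in E^\Gamma$ takes distinct values and that $\{x\in U:yx\in U\}$ restricts onto $E^D$. If $g<\frac{\sqrt3}{2}\min\{b,c\}$ or $g<\frac23\max\{b,c\}$, then $V$ or $W$ has a tangent at every point of $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Unless we say otherwise, ``stable'' and ``fixed'' refer to $\Sym(D)\times\Sym(D')$. By \eqref{mds}, $U|_D=E^D$, and $V$ and $W$ restrict injectively both to $D$ and to $D'$. Hence a nonzero stable subspace $K$ of $V$ or $W$ has no common zero in $D$, and $(UK)|_D=E^D$.

Choose a nonzero fixed vector $u\in U_0$. It has no zero in $D'$, so we may define
$$\langle f,f'\rangle=\sum_{P\in D'}f(P)f'(P)/u(P).$$
For $K\subseteq V$, put $K^\sharp=(UK)(-D)+uV$ and $\chi(K)=\dim(K^\sharp/uV)$. For subspaces of $W$, use $uW$ in place of $uV$. Note that $\langle uV,W^\sharp\rangle=\langle V^\sharp,uW\rangle=0$. Since $V^\sharp\subseteq W^\perp(-D)$, we have $\chi(V)\le g$, and likewise $\chi(W)\le g$.

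Let $K$ be a nonzero stable subspace of $V$ that minimizes $\lambda=\chi(K)/\dim K$. Then $\lambda\le g/b<1$, and every nonzero stable $Y\subseteq K$ satisfies
\begin{equation}\label{min}
\dim\frac{UK+uV}{UY+uV}=\dim(K^\sharp/Y^\sharp)\le\lambda\dim(K/Y).
\end{equation}
Define $K'\subseteq W$ and $\lambda'<1$ in the same way. We proceed through four claims.

\claim{1} For each $x\in U_0$ there is a unique $\hat x\in E^\Gamma$ that equals $x/u$ on $D'$ and satisfies $\Sigma(\hat xUKK')=0$.

\pfclaim{1} Uniqueness holds because $(UKK')|_D=E^D$. For existence we may assume that $x$ is fixed. Consider the stable subspaces
$$Y=\{k\in K:\langle xk,(K')^\sharp\rangle=0\},\qquad Y'=\{k'\in K':\langle xk',K^\sharp\rangle=0\}.$$
The space $Y$ contains the kernel of multiplication by $x$ from $K$ to $K^\sharp/uV$. So $Y\ne0$, and similarly $Y'\ne0$.

For $k\in Y$, the functional $\langle xk,\cdot\rangle$ on $UK'$ vanishes on $(UK')(-D)$. It therefore has the form $s\mapsto-\sum_Df_ks$ for some $f_k\in E^D$. Define $f'_{k'}$ for $k'\in Y'$ in the same way. Computing $\langle xk,x'k'\rangle$ in two ways for all $x'\in U$, we get $f_kk'=f'_{k'}k$ on $D$. Neither $Y$ nor $Y'$ has a common zero in $D$, so there is a single $f\in E^D$ with $f_k=fk$ and $f'_{k'}=fk'$.

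Let $\hat x$ equal $f$ on $D$ and $x/u$ on $D'$. Then $\Sigma(\hat xUYK')=\Sigma(\hat xUKY')=0$. In particular $\langle xK',Y^\sharp\rangle=0$, so $K'/Y'$ embeds in the dual of $K^\sharp/Y^\sharp$. By \eqref{min} and symmetry,
$$\dim(K'/Y')\le\lambda\dim(K/Y),\qquad\dim(K/Y)\le\lambda'\dim(K'/Y').$$
Thus $Y=K$, which proves the claim.

\medskip

The map $x\mapsto\hat x$ is linear and equivariant, with $u\hat x=x$ and $\hat u=1$. Let $\hat U_0$ be its image. For a stable subspace $X$, the elements of $\hat U_0X$ that are supported on $D$ form a stable subspace. If each of them has a zero in $D$, then they have a common zero, so this subspace is trivial. In that case $x\mapsto\hat x(P)$ is a tangent for $X$ at every $P\in D$. It therefore suffices to show, for $X=U$, $V$, or $W$ as appropriate, that
\begin{equation}\label{goal}
\mbox{every element of $\hat U_0X$ that is supported on $D$ has a zero in $D$.}
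\end{equation}

Put
$$V^+=V+\hat U_0K,\quad W^-=W\cap(UV^+)^\perp,\quad h=\dim(V^+/V),\quad\nu=\dim(W/W^-).$$
Define $W^+$, $V^-$, $h'$, $\nu'$ symmetrically. By Claim 1, we have $K'\subseteq W^-$ and $K\subseteq V^-$. By definition,
\begin{equation}\label{orth}
\Sigma(\hat U_0UKW^-)=0.
\end{equation}

\claim{2} The space $V^+$ restricts injectively to $D'$, and we have $h<\dim K$ and $\nu\le\lambda h$.

\pfclaim{2} The first statement holds because $V^+$ is orthogonal to $UK'$, which restricts onto $E^D$. Since $uV^+\subseteq K^\sharp$, it follows that $h\le\chi(K)<\dim K$.

Take a fixed basis $x_1,x_2,\dots$ of $U_0$, and set
$$X_0=V,\qquad X_i=X_{i-1}+\hat x_iK,\qquad Y_i=\{k\in K:\hat x_ik\in X_{i-1}\}.$$
Each $Y_i$ is stable, and it is nonzero because $h<\dim K$. Multiplication by $\hat x_i$ takes $UY_i+uV$ into $UX_{i-1}$. Hence \eqref{min} gives $\dim(UX_i/UX_{i-1})\le\lambda\dim(X_i/X_{i-1})$. Summing over $i$, we obtain $\nu\le\dim(UV^+/UV)\le\lambda h$.

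\medskip

We can now prove (1). If $f\in\hat U_0U$ is supported on $D$, then by \eqref{orth} the diagonal bilinear form on $E^D$ with entries $f(P)$ vanishes on $K\times W^-$. As $\dim K+\dim W^->c=m$, the form is singular. This is \eqref{goal} for $X=U$. From here on we assume the hypotheses of (2).

\claim{3} If $2\nu-h<c-g$, then \eqref{goal} holds for $X=V$.

\pfclaim{3} Choose $\Delta\subset D$ of size $d=c-\nu-1$. By \eqref{mds}, $W^-$ restricts onto $E^\Delta$, and the kernel is spanned by one vector $w$. We take $w$ to be fixed by $\Sym(\Delta)\times\Sym(D')$, so it has no zero in $D'$. Put
$$U_\Delta=U(-(D\setminus\Delta)),\qquad M=U_0W^-+wU_\Delta,\qquad H=M/wU_\Delta.$$
Since $M\subseteq(V^+)^\perp(-D)$, Claim 2 gives $\dim M\le g+c-h$. No nonzero element of $U$ is supported on $\Delta$, as $n-d\ge a$. Hence $\dim wU_\Delta=a-m+d\ge d+2$, and
\begin{equation}\label{H}
\dim H\le g-h+\nu-1<d.
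\end{equation}

Let $k\in K$ be a nonzero fixed vector. For $P\in\Delta$, choose $x_P\in U$ with $yx_P\in U$ whose restriction to $D$ is the indicator function of $P$. Define $\xi:M\to E^\Delta$ by
$$\xi(s)(P)=-\langle s,kx_P\rangle/k(P).$$
By \eqref{orth}, $\langle M,kU_0\rangle=0$, so $\xi$ depends only on the restrictions $x_P|_D$. Also by \eqref{orth},
\begin{equation}\label{xi}
\xi(xw')=(\hat xw')|_\Delta\qquad(x\in U_0,\ w'\in W^-).
\end{equation}
For distinct $P,Q\in\Delta$, both $(y-y(P))x_P$ and $(y-y(Q))x_Q$ lie in $U_0$. Therefore $\langle wx_Q,kyx_P\rangle$ equals both $y(P)\langle wx_Q,kx_P\rangle$ and $y(Q)\langle wx_Q,kx_P\rangle$, and so $\xi(wx_Q)(P)=0$. Consequently there is an $\eta\in E^\Delta$ with
$$\xi(wx)=\eta\cdot x|_\Delta\qquad(x\in U_\Delta).$$
Taking $x=u$ in \eqref{xi} shows that $\xi$ is onto, so \eqref{H} forces $\eta\ne0$. By equivariance under $\Sym(\Delta)$, $\eta$ has no zero.

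For $s\in M$ and $f\in U^\perp$, define
$$[s,f]=\sum_{D'}sf/w+\sum_\Delta\xi(s)f/\eta.$$
We have $[wx,f]=\Sigma(xf)=0$ for $x\in U_\Delta$, and $[s,vw]=\Sigma(sv)=0$ for $v\in V$. Put $Z=W^-/Ew\cong E^\Delta$. Each $x\in U_0$ thus gives a map $Z\to H$, $w'\mapsto xw'$, and each $v\in V$ gives a map $Z\to H^*$, $w''\mapsto[\cdot,vw'']$. By \eqref{xi},
$$[xw',vw'']=\sum_{D'}xvw'w''/w+\sum_\Delta\hat xvw'w''/\eta,$$
which is symmetric in $w'$ and $w''$.

Now let $f=\sum_i\hat x_iv_i\in\hat U_0V$ be supported on $D$. Then $\sum_ix_iv_i=0$, so
$$\sum_i[x_iw',v_iw'']=\sum_\Delta fw'w''/\eta.$$
By \eqref{H} and Lemma \ref{sing}, this form on $E^\Delta$ is singular. Hence $f$ has a zero in $\Delta$, as claimed.

\claim{4} We have $2\nu-h<c-g$ or $2\nu'-h'<b-g$.

\pfclaim{4} Suppose that both inequalities fail. By Claim 2, we can then write $h=(1+\sigma)\nu$ and $h'=(1+\sigma')\nu'$ with $0<\sigma,\sigma'<1$. Moreover,
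$$\lambda\ge\frac1{1+\sigma},\qquad\nu'\ge\frac{b-g}{1-\sigma'}.$$
Since $(V^-)^\sharp\subseteq(W^+)^\perp(-D)$, we have $\chi(V^-)\le g-h'$. The minimality of $\lambda$ now gives $b-\nu'\le(1+\sigma)(g-h')$, that is,
$$b-g+(\sigma+\sigma'+\sigma\sigma')\nu'\le\sigma g.$$
Inserting the lower bound for $\nu'$, we get $(b-g)(1+\sigma+\sigma\sigma')\le\sigma(1-\sigma')g$. This and the symmetric inequality can be rewritten as
$$1-\frac gb\le\frac{\sigma(1-\sigma')}{1+2\sigma},\qquad 1-\frac gc\le\frac{\sigma'(1-\sigma)}{1+2\sigma'}.$$
Each right side is less than $1/3$, so $g>\frac23\max\{b,c\}$. The maximum of $\sigma(1-\sigma)/(1+2\sigma)$ on $[0,1]$ is $1-\sqrt3/2$, so the product of the right sides is at most $(1-\sqrt3/2)^2$. Thus $g\ge\frac{\sqrt3}{2}\min\{b,c\}$ as well, contrary to our hypothesis.

\medskip

Claim 4, together with Claim 3 and its symmetric version, proves (2).
\end{proof}

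\section{Trios on the circle}

Here we prove Theorem \ref{circle}. Lemma \ref{lift} reduces linearity to the solvability of a system of equations, and Lemmas \ref{interp} and \ref{local} produce a solution from a tangent.

Call a set {\em elementary} if it is a nonempty finite union of disjoint open subintervals of $(0,1)$, its {\em pieces}. For elementary sets $A$ and $B$ with pieces $A_i$ and $B_j$, the {\em system of $(A,B)$} has unknowns $\kappa,s_i,t_j$. It contains the equation
\begin{equation}\label{sys}
s_i+t_j+\ell\kappa=s_{i'}+t_{j'}
\end{equation}
whenever $\ell\in\{0,1\}$ and the real intervals $A_i+B_j$ and $A_{i'}+B_{j'}+\ell$ meet. A solution is {\em nontrivial} if $\kappa\ne0$ or the $s_i$ are not all equal.

\begin{lemma}\label{lift}
An elementary trio $(A,B,C)$ with $\delta<\mu_1$ is linear if either of the following holds:
\begin{enumerate}
\item the system of $(A,B)$ has a nontrivial solution in a field of characteristic zero;
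\item some map $x\mapsto Nx$ with $N\ge1$ takes $A$ and $B$ into closed arcs of total length less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (2), lift the arcs to real intervals $I$ and $J$, and choose integers with $NA_i+s_i\subseteq I$ and $NB_j+t_j\subseteq J$. Since $I+J$ has length less than $1$, these satisfy \eqref{sys} with $\kappa=N$. So we may assume (1). The equations have integer coefficients, so we may take an integer solution with $\kappa\ge0$.

Suppose first that $\kappa=0$. We then have functions $s$ on $A$ and $t$ on $B$, not both constant, for which $s(x)+t(x')$ depends only on $x+x'\in\T$. We show by induction on the total number of their values that
\begin{equation}\label{two}
\mu(A+B)\ge\mu(A)+\mu(B)+\min\{\mu(A),\mu(B)\},
\end{equation}
which contradicts $\delta<\mu_1$. If one function, say $t$, is constant, then the level sets of $s$ have disjoint sums with $B$, and Theorem \ref{Kn} gives \eqref{two}. Otherwise, let $A'$ and $B'$ be the sets where $s$ and $t$ are largest, with $\mu(A')\le\mu(B')$, say. The set $A'+B'$ has measure at least $2\mu(A')$ and is disjoint from $(A\setminus A')+B$. So \eqref{two} for $(A\setminus A',B)$ implies \eqref{two} for $(A,B)$.

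Thus $\kappa>0$. For a large prime $p$, consider the sets of integers
$$X=\bigcup_i\{\kappa k+ps_i:k/p\in A_i\},\qquad Y=\bigcup_j\{\kappa l+pt_j:l/p\in B_j\}.$$
By \eqref{sys}, the sum of two such integers depends only on $k+l$ mod $p$. Hence $|X+Y|\le(1-\mu(C))p+O(1)$, and Theorem \ref{Z} applies with $r=\delta p+O(1)$ and a difference $d$ that divides $\kappa$.

Put $N=\kappa/d$ and reduce mod $p$. The points of $\frac1p\Z$ in $A$ and in $B$ are taken by $x\mapsto Nx$ into arcs of lengths $\mu(A)+\delta+O(1/p)$ and $\mu(B)+\delta+O(1/p)$. The images of those in $C$ avoid an arc of length $\mu(A)+\mu(B)-O(1/p)$. We finish by letting $p\to\infty$ along primes for which $N$ is constant and the arcs converge.
\end{proof}

We now pass from sets to subspaces. Let $p$ be a large prime, let $z$ be an indeterminate, and put $R=\C(z)[y]/(y^p-zy-1)$. Let $E$ be the splitting field of $y^p-zy-1$ and let $\Gamma\subset E$ be its set of roots. The polynomial is irreducible, being linear in $z$. The critical points of $z=(y^p-1)/y$ in $\C$ are simple and have distinct critical values, so the Galois group contains a transposition. As $p$ is prime, the Galois group is $\Sym(\Gamma)$. We identify $E^\Gamma$ with the polynomials over $E$ of degree less than $p$; its fixed elements then form $R$.

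To elementary sets $A,B,C$ we attach the $\Sym(\Gamma)$-stable spaces $U,V,W$ spanned by the $y^k$ with $k/p$ in $A,B,C$, respectively. We write $x_i$ for the part of $x\in U$ that belongs to $A_i$, and $v_j$ for the part of $v\in V$ that belongs to $B_j$. Let $U_1$ be spanned by the $y^k$ for which $k/p$ and $(k+1)/p$ lie in the same piece of $A$, and define $V_1$ likewise. We take any $D\subset\Gamma$ of size
$$m=\dim U_1-1=\mu(A)p+O(1).$$
Then $m\le\dim U-2$, and $U_1|_D=E^D$ by \eqref{mds}.

Let $\mathcal R$ be the kernel of the multiplication map $U\otimes V\to E^\Gamma$, and put $\mathcal R_1=\mathcal R\cap(U_1\otimes V)$. Each equation \eqref{sys} comes with elements
\begin{equation}\label{basic}
y^k\otimes y^l-(1+zy)^\ell y^{k'}\otimes y^{l'}\in\mathcal R_1,\qquad k+l=k'+l'+\ell p,
\end{equation}
whose exponents belong to the corresponding pieces. Suppose that $B$ has $e$ pieces, and let $E_0^e$ be the space of vectors in $E^e$ with coordinate sum zero. The map $x\otimes v\mapsto(xv_1,\dots,xv_e)$ restricts to a map $\partial:\mathcal R\to(E_0^e)^\Gamma$.

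We say that $B$ is {\em connected over $A$} if every partition of $B$ into nonempty unions of pieces $B^{(0)},\dots,B^{(\rho)}$, with $\rho\ge1$, satisfies
\begin{equation}\label{conn}
\sum_{i=0}^\rho\mu(A+B^{(i)})>\mu(A+B)+\rho\mu(A).
\end{equation}

\begin{lemma}\label{interp}
If $B$ is connected over $A$ and $p$ is large, then $\mathcal F=\partial\mathcal R_1$ restricts onto $(E_0^e)^D$.
\end{lemma}

\begin{proof}
Suppose not. For $Q\notin\Delta\subset\Gamma$, let $M_Q(\Delta)$ be the space of values at $Q$ of the elements of $\mathcal F$ that vanish on $\Delta$. By symmetry, its dimension depends only on $|\Delta|$. This dimension is nonincreasing, and it is less than $e-1$ for $|\Delta|\ge m-1$. So for some $d\le m+e$ it takes the same value $e-1-\rho_0$, with $\rho_0\ge1$, at the sizes $d$ and $d+1$. Exchanging one point at a time, we see that $M_Q=M_Q(\Delta)$ is the same for all $d$-sets $\Delta$ not containing $Q$.

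The module $M=\prod_QM_Q$ therefore contains every element of $\mathcal F$ that has $d$ zeros. Fix a $d$-set $\Delta$, and suppose that $f\in\mathcal F$ has $f(Q)\in M_Q$ for all $Q\in\Delta$. For each such $Q$ there is an $f_Q\in\mathcal F$ that agrees with $f$ at $Q$ and vanishes on $\Delta\setminus\{Q\}$ and at one more point. All the $f_Q$ and $f-\sum f_Q$ lie in $M$, so $f\in M$. Hence
$$\dim(\mathcal F+M)-\dim M\le\rho_0d.$$

Both $\mathcal F$ and $M$ are $\Sym(\Gamma)$-stable, so they are defined over $\C(z)$. We use the coefficients of polynomials as coordinates and take limits in the Grassmannians as $z\to0$. The limit $M_0$ of $M$ is a submodule of $R_0\otimes\C_0^e$ of codimension $\rho_0p$, where $R_0=\C[y]/(y^p-1)$.

For $s\in\Z_p$, let $J_s$ be the set of those $j$ for which $s\equiv k+l$ with $l/p\in B_j$ and with $k/p$ and $(k+2)/p$ in the same piece of $A$. Let $T_s\subseteq\C_0^e$ be spanned by the differences $\mathbf e_j-\mathbf e_{j'}$ of standard basis vectors with $j,j'\in J_s$. The image of \eqref{basic} under $\partial$ is $y^{k+l}(\mathbf e_j-\mathbf e_{j'})$, so the limit of $\mathcal F$ contains $\mathcal F_0=\bigoplus_sy^sT_s$. The dimension of a sum cannot increase in the limit. Thus the function
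$$\Theta(L)=\dim(\mathcal F_0+L)-\dim L-\frac dp\operatorname{codim}L$$
on submodules of $R_0\otimes\C_0^e$ satisfies $\Theta(M_0)\le0$.

The function $\Theta$ is submodular, so it has a unique smallest minimizer. This minimizer is proper, since $\Theta$ vanishes on the whole module. By uniqueness, it is invariant under the automorphisms that multiply $y$ by a $p$-th root of unity. It therefore equals $R_0\otimes L$ for a subspace $L\subset\C_0^e$ of some codimension $\rho\ge1$, and
\begin{equation}\label{sum}
\sum_s\dim\big((T_s+L)/L\big)\le\rho d.
\end{equation}

The images of the $\mathbf e_j$ in $\C^e/L$ are nonzero and span a space of dimension $\rho+1$. Choose an ordered basis among them, and sort the pieces $B_j$ by the first member of the associated flag that contains the image of $\mathbf e_j$. This gives a partition $B^{(0)},\dots,B^{(\rho)}$. If $J_s$ meets $k$ of the parts, then $\dim((T_s+L)/L)\ge k-1$. For all but $O(1)$ values of $s$, we have $J_s=\{j:s/p\in A+B_j\}$. So \eqref{sum} yields
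$$\sum_i\mu(A+B^{(i)})-\mu(A+B)\le\rho\mu(A)+O(1/p).$$
There are only finitely many partitions, so this contradicts \eqref{conn} for large $p$.
\end{proof}

\begin{lemma}\label{local}
Let $p$ be large, and let $\zeta\in D$.
\begin{enumerate}
\item If $U$ has a tangent at $\zeta$, then the system of $(A,A)$ has a nontrivial solution in $E$ with $t_i=s_i$ for all $i$.
\item If $V$ has a tangent at $\zeta$ and $B$ is connected over $A$, then the system of $(A,B)$ has a nontrivial solution in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we set $B=A$ and $V=U$. Let $\tau$ be the tangent. Call the relations $yx\otimes v-x\otimes yv$, with $x\in U_1$ and $v\in V_1$, {\em shifts}. Those with $x\in U_1(-D)$ show that $\tau$ vanishes on $(y-\zeta)U_1(-D)$. This space is the common kernel, in $U_0$, of the functionals $x\mapsto x_i(\zeta)$ and the derivative $x\mapsto x'(\zeta)$. Hence
$$\tau(x)=\kappa_0\zeta x'(\zeta)+\sum_is_ix_i(\zeta)$$
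for some $\kappa_0,s_i\in E$. As $\tau\ne0$, either $\kappa_0\ne0$ or the $s_i$ are not all equal. Extend $\tau$ to $U$ by this formula, and for $t\in E^e$ put
$$\omega_t(x\otimes v)=\tau(x)v(\zeta)+x(\zeta)\Big(\kappa_0\zeta v'(\zeta)+\sum_jt_jv_j(\zeta)\Big).$$
Every $\omega_t$ vanishes on the shifts and on $\mathcal R\cap(U_0\otimes V)$. Its value on \eqref{basic} is
$$\zeta^{k+l}(s_i+t_j+\ell\kappa-s_{i'}-t_{j'}),\qquad\kappa=\kappa_0(p-z\zeta^{1-p}).$$
The factor $p-z\zeta^{1-p}$ is nonzero because $\zeta$ is a simple root. So it is enough to find a suitable $t$ for which $\omega_t$ vanishes on $\mathcal R$. For $Q\in D$, let $x_Q\in U_1$ restrict on $D$ to the indicator function of $Q$.

In case (1), take $t_i=s_i$. Then $\omega_t$ is symmetric, so it vanishes on all relations in $U_0\otimes U+U\otimes U_0$. The image of any relation in $(U/U_0)^{\otimes2}=E^{D\times D}$ has zero diagonal. The images of the shifts $yx_Q\otimes x_{Q'}-x_Q\otimes yx_{Q'}$ span all such matrices. Thus $\omega_t$ vanishes on $\mathcal R$.

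In case (2), we first show that $\omega_0(q)=0$ if $q\in\mathcal R$ and $\partial q$ vanishes on $D$. Modulo $U_0\otimes V$, write $q=\sum_{Q\in D}x_Q\otimes v_Q$. All parts of $v_Q$ vanish at $Q$, so $v_Q\in(y-Q)V_1$. Since $(y-Q)x_Q\in U_0$, we can subtract shifts to move $q$ into $U_0\otimes V$. Hence $\omega_0(q)=0$.

Now assume only that $\partial q$ vanishes at $\zeta$. By Lemma \ref{interp}, there is a $q_1\in\mathcal R_1$ with $\partial q=(y-\zeta)\partial q_1$ on $D$. Let $q_2\in\mathcal R$ be obtained from $q_1$ by multiplying the first factors by $y-\zeta$. As $\tau((y-\zeta)x)=\kappa_0\zeta x(\zeta)$ for $x\in U_1$, we have $\omega_0(q_2)=0$. The previous paragraph gives $\omega_0(q-q_2)=0$, so $\omega_0(q)=0$. Therefore, on $\mathcal R$, the functional $\omega_0$ is a linear combination of the coordinates of $\partial q(\zeta)$. This says that some $\omega_t$ vanishes on $\mathcal R$.
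\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
The arc for $A$ in the definition of linearity has length $1-\mu(B)-\mu(C)$, and similarly for $B$ and $C$. So we may replace the sets by small open neighborhoods. After deleting the point $0$, we have an elementary trio. In cases (1) and (2) we can take all endpoints in $\frac1q\Z$ for some integer $q$. In case (3) we keep $B=-A$ and $\mu(A)\le\mu(C)$ by enlarging $A$ much less than $C$.

We will repeatedly {\em trim} a set, that is, shorten each of its pieces slightly at both ends. A sufficiently small trimming preserves the systems \eqref{sys}, connectedness, and all strict inequalities among the measures. After one set has been trimmed, we have $\delta>0$, and $A+B+C$ is bounded away from $0$. For large $p$, the identity $y^p=1+zy$ then shows that every element of $UVW$ has constant term zero. The constant term of $f$ equals $\Sigma(\theta f)$ for some nonzero $\theta\in R$, because the trace form of $R$ is nondegenerate. So $\Sigma(UV\cdot\theta W)=0$, and the parameter of Section 3 is $g=\delta p+O(1)$. A tangent for $\theta W$ is also a tangent for $W$.

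\medskip

\noindent{\em Cases (1) and (2).} We use induction on the integer $q\delta$. If $\delta=0$, then Theorem \ref{Kn} and Lemma \ref{lift}(2) apply. Let $\delta>0$, and name the sets so that $A$ has the largest measure.

Suppose that some partition of $B$ violates \eqref{conn}. The numbers $\delta_i=\mu(A+B^{(i)})-\mu(A)-\mu(B^{(i)})$ then have sum at most $\delta$. So $\delta_i/\mu(B^{(i)})\le\delta/\mu(B)$ for some $i$. Let $C'\supseteq C$ be the interior of the complement of $-(A+B^{(i)})$, with $0$ deleted. The trio $(A,B^{(i)},C')$ has deficit $\delta_i<\delta$, and none of the three ratios of deficit to measure has increased. By induction, it is linear. Its arcs for $A$ and $C'$ have total length $1-\mu(B^{(i)})+\delta_i<1$, so Lemma \ref{lift}(2) applies to $(A,C,B)$.

We may thus assume that $B$, and likewise $C$, is connected over $A$. Trim $B$ and $C$, so that both have smaller measure than $A$. For large $p$, Proposition \ref{tangent}(2) applies to $U,V,\theta W$ and gives a tangent for $V$ or $W$. By Lemma \ref{local}(2), the system of $(A,B)$ or of $(A,C)$ has a nontrivial solution. By Lemma \ref{lift}, the untrimmed trio is linear.

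\medskip

\noindent{\em Case (3).} Trim $A$, so that $\dim V,\dim W>m$ for large $p$. Choose disjoint sets $D_V,D_W\subset\Gamma\setminus D$ of sizes $\dim V-m$ and $\dim W-m$. Restrict $U$, $V(-D_V)$, and $(\theta W)(-D_W)$ to $\Gamma\setminus(D_V\cup D_W)$. By \eqref{mds}, these restrictions are injective. They satisfy the assumptions of Section 3 with $b=c=m$ and the same $g$.

Proposition \ref{tangent}(1) now gives a tangent for $U$. By Lemma \ref{local}(1), the system of $(A,A)$ has a nontrivial solution with $t_i=s_i$. The untrimmed $B$ has pieces $1-A_j$, so the same $\kappa$ and $s_i$, together with $t_j=-s_j$, solve the system of $(A,B)$. Lemma \ref{lift} completes the proof.
\end{proof}

\section{Trios in groups of prime order}

It remains to deduce Theorem \ref{prime}. We discard a few elements in order to reach the circle, and then restore them.

\begin{proof}[Proof of Theorem \ref{prime}]
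By Theorem \ref{small}, we may assume that $r\ge c_0p/2$. All error terms below refer to $p\to\infty$ and are uniform in the trio.

Let $T(x)$ count the solutions of $a+b+c=x$ in $A\times B\times C$, so that $T(0)=0$. Write $\hat A(j)=\sum_{a\in A}e^{-2\pi ija/p}$. Fourier inversion and Parseval's identity give
$$T(\pm x)\le p\max_j|\hat A(j)|\,|e^{2\pi ijx/p}-1|.$$
For each $\eta>0$, at most $\eta^{-2}$ frequencies have $|\hat A(j)|\ge\eta p$. Dirichlet's approximation theorem therefore gives an $x\ne0$ with $T(\pm x)=o(p^2)$. After a dilation, $x=1$.

By Theorem \ref{removal}, we can remove $o(p)$ elements to obtain subsets $A',B',C'$ whose sum avoids $0$ and $\pm1$. In case (3), we remove $o(p)$ more so that $B'=-A'$ and $|A'|\le|C'|$. The new deficit is $r'=r+o(p)$, and all three sizes are at least $r'+3$.

Replace each element $k$ of these subsets by the closed arc of length $1/p$ centered at $k/p$. This gives a trio in $\T$ of deficit $(r'-1)/p$. For large $p$, it is linear by Theorem \ref{circle}. The multiplier $N$ is less than $p$, since otherwise each small arc would be mapped onto $\T$. After dilating $\Z_p$ by $N$, the sets $A',B',C'$ lie in intervals of at most $|A'|+r'$, $|B'|+r'$, $|C'|+r'$ elements. Any two of these three numbers have sum at most $p$.

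We can therefore regard $B'+C'$ as a sum of sets of integers and apply Theorem \ref{Z}. Its difference is $1$, because $|B'|\ge r'+3$. So $B'+C'$ contains an interval of $|B'|+|C'|-1$ elements. The whole of $-A$ avoids this interval, and hence $A$ itself lies in an interval of $|A'|+r'$ elements. In the same way, $B$ lies in an interval of $|B'|+r'$ elements.

Now $A+B$ can also be regarded as a sum of sets of integers, and $|A+B|\le p-|C|=|A|+|B|+r-1$. Theorem \ref{Z} gives the required progressions for $A$ and $B$. It also gives a progression in $A+B$ with the same difference and $|A|+|B|-1$ terms. The complement of this progression in $\Z_p$ is a progression of $|C|+r$ terms that contains $-C$.
\end{proof}

\end{document}
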